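\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GIC}{\mathcal{G}_{\mathrm{IC}}}
\newcommand{\wedgek}{\mathord{\wedge}^k}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Simple spectrum for almost every continuous cocycle]
{Almost every continuous cocycle has simple Lyapunov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

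\begin{abstract}
We show that, over any non-atomic ergodic system, continuous linear cocycles with
simple Lyapunov spectrum are dense, and indeed prevalent. This holds in every
dimension, for real, complex and symplectic cocycles.
The same is true in the class $C^\alpha$ if $\alpha$ is less than half
the recurrence rate of the base. In particular it is true for small $\alpha>0$ over every
ergodic measure of positive entropy of a diffeomorphism.
For prevalence, the factor one half is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Furstenberg and Kesten~\cite{FurKes} showed that a stationary product of random
matrices grows at a definite exponential rate.
A product of $d\times d$ matrices has in fact $d$ such rates, its Lyapunov exponents,
and an old question is whether they are typically all different.
For independent identically distributed factors they are, by the work of
Guivarc'h and Raugi~\cite{GuiRau} and of Gol'dsheid and Margulis~\cite{GolMar}.

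\smallskip

We study this question with no independence at all.
Let $T$ be an ergodic automorphism of a non-atomic probability space $(X,\mu)$,
and let $A: X \to \GL(d,\R)$ be measurable, with $\log\|A^{\pm1}\|$ integrable.
The exponents
$$
\lambda_1(A) \ge \ldots \ge \lambda_d(A)
$$
of the cocycle $A$ are the almost sure growth rates of the singular values of
$$
A^n(x) = A(T^{n-1}x) \cdots A(Tx) A(x).
$$
The spectrum is \emph{simple} if they are distinct, and \emph{one-point} if they coincide.
The base $(T,\mu)$ is kept fixed, and $A$ varies in some class of maps.

\smallskip

For measurable cocycles much is known.
Simple spectrum is dense in the uniform topology,
by Knill~\cite{Kni} for $\SL(2,\R)$ and by Arnold and Cong~\cite{ArCon2} in any dimension.
It is also dense in the $L^p$ topologies~\cite{ArCon}, where nevertheless
the generic cocycle has one-point spectrum, as shown by Arbieto and Bochi~\cite{ArBoc}.
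Continuous cocycles also tend to lose their exponents: generically, the Oseledets splitting is
either trivial or dominated~\cite{Boc,BocVi}.

Whether Knill's theorem holds for continuous cocycles was recorded as an open question
in~\cite{ArBoc}.
For $\SL(2,\R)$ it was answered by Avila and Damanik~\cite{AvDam}
and by Avila~\cite{Avi}, who proved density of positive exponents in all the usual regularity classes.
Xu~\cite{Xu} extended this to the top exponent of symplectic and pseudo-unitary cocycles.
These proofs rest on Kotani theory. They need the group to act on a Hermitian symmetric
space, and they only exclude that all the exponents vanish.
Density of simple spectrum over a general base, and even density of a positive exponent
in $\SL(d,\R)$ for $d>2$, are described as open in~\cite{Xu} and~\cite{BBCMVX}.

\smallskip

In this paper we prove that simple spectrum is dense among continuous cocycles,
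in any dimension and over any base; see theorem~\ref{t.cont} below.
More is true: one random continuous perturbation, as small as we please,
makes the spectrum of any given cocycle simple with probability one.
Thus simple spectrum is prevalent, although it may be meager.

We also determine how regular the perturbation can be in terms of recurrence.
If most orbits need a time $\delta^{-R}$ to return within distance $\delta$
of their starting point, along some sequence $\delta\to0$,
then it can be taken of class $C^\alpha$ for any $\alpha<R/2$ (theorem~\ref{t.holder}).
An example shows that $R/2$ cannot be replaced by a larger number (theorem~\ref{t.sharp}).

\smallskip

These statements should be compared with the theory of H\"older cocycles over
hyperbolic systems, developed by Bonatti and Viana~\cite{BonVi}, Avila and Viana~\cite{AvVi}
and Viana~\cite{Via}.
That theory allows every H\"older exponent, but it needs a measure with local product structure.
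Our results show that, for small H\"older exponents, positive entropy alone is enough.
They also apply to many systems of zero entropy, such as all minimal translations of tori.

\smallskip

The proof has two steps.
Independent perturbations on small cells separate the singular values of the
first return cocycle to a suitable set.
A second perturbation, supported on that set, turns this finite time information into a gap
between the exponents.
Knill~\cite{Kni} already used an induced cocycle, together with the subharmonicity
method of Herman~\cite{Her}. Our theorem~\ref{t.formula} is a substitute for Herman's
inequality that holds for all the exponents and for perturbations of any size.
The effect of independent noise on singular values is studied in~\cite{AFGQ},
and random perturbations at infinitely many scales were used for Schr\"odinger operators
by Chulaevsky~\cite{Chu}.
The example borrows from the sum rules of Deift and Killip~\cite{DeiKil}
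and from the local use of harmonic measure in~\cite{Avi}.

\section{Statement of the results} \label{s.2}

Let $X$ be a compact metric space, $\mu$ a non-atomic Borel probability measure on $X$,
and $T: X \to X$ a Borel automorphism that preserves $\mu$ and is ergodic.
Let $d\ge 2$, let $\K$ be $\R$ or $\C$, and let $G$ be one of the groups
$$
\GL(d,\K), \qquad \SL(d,\K), \qquad \Sp(d,\K) \quad \text{($d$ even).}
$$
We put $G'=\SL(d,\K)$ in the first case and $G'=G$ in the others.
Denote by $\GIC$ the set of measurable maps $A:X\to G$ such that
$\log\|A^{\pm1}\|$ is integrable. Norms of matrices are Euclidean operator norms.

As usual, $C^0$ means continuous and $C^\alpha$ means $\alpha$-H\"older for $0<\alpha\le1$.
If $X$ is a closed Riemannian manifold we also allow $\alpha>1$.
The norm is written $\|\mathord{\cdot}\|_\alpha$.

We say that \emph{simple spectrum is prevalent in $C^\alpha$} if, for every $\eta>0$,
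there is a compactly supported probability measure $\nu$ on
$$
\{B \in C^\alpha(X,G') ;\; \|B-I\|_\alpha<\eta\}
$$
such that, for every $A\in\GIC$, the cocycle $x \mapsto A(x)B(x)$ has simple spectrum
for $\nu$-almost every $B$.
This is the notion of~\cite{HSY}, written multiplicatively.
It implies that the cocycles with simple spectrum are dense in $C^\alpha(X,G)$.

\begin{theorem} \label{t.cont}
Simple spectrum is prevalent in $C^0$.
In particular, the cocycles with simple Lyapunov spectrum are dense in $C^0(X,G)$.
\end{theorem}

\begin{rem}
The cocycle $A$ in the definition need not be continuous or bounded.
So the set of cocycles with one-point spectrum, which is $L^p$-residual by~\cite{ArBoc},
is negligible in the sense above.
\end{rem}

For $\delta>0$, let
$$
\tau_\delta(x) = \inf\{n\ge1 ;\; \dist(T^n x,x)\le\delta\}.
$$
We define the \emph{recurrence rate} of the system by
$$
R = \sup \Big\{ s\ge0 ;\;
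\liminf_{\delta\to0} \mu\{\tau_\delta\le\delta^{-s}\} = 0 \Big\}.
$$
Only a sequence of scales matters here.
For rapidly mixing systems, recurrence rates are known to agree with the
dimension of the measure under mild assumptions, see~\cite{Sau}.

\begin{theorem} \label{t.holder}
Let $0<\alpha<R/2$.
Assume either that $X$ has finite upper box dimension and $\alpha\le1$,
or that $X$ is a closed manifold.
Then simple spectrum is prevalent in $C^\alpha$.
\end{theorem}

\begin{corollary} \label{c.examples}
For $X$ and $\alpha$ as in the second sentence of theorem~\ref{t.holder},
simple spectrum is prevalent in $C^\alpha$ in each of the following cases:
\begin{itemize}
\item[(a)]
$T$ and $T^{-1}$ are $L$-Lipschitz, $\mu$ has entropy $h>0$, and $\alpha<h/\log L$;
\item[(b)]
$T$ is any minimal translation of a torus, and $\alpha<1/2$;
\item[(c)]
$T$ is the translation of $\R^m/\Z^m$ by a Lebesgue typical vector, and $\alpha<m/2$.
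\end{itemize}
\end{corollary}

Case~(a) covers every ergodic measure of positive entropy of a subshift or
of a $C^1$ diffeomorphism.

\smallskip

Some bound on $\alpha$ is needed, because KAM theory gives non-negligible sets
of very smooth quasiperiodic cocycles with zero exponents; see the discussion in~\cite{Avi}.
The bound in theorem~\ref{t.holder} is the exact one.
Let $\mathsf{R}_\theta$ denote the rotation of the plane by the angle $\theta$.

\begin{theorem} \label{t.sharp}
There is a minimal isometry of a Cantor set of finite box dimension, with $R=1$,
that has the following property.
For $1/2<\alpha\le1$, if $B : X\to\SL(2,\R)$ is sufficiently $C^\alpha$-close to
the identity, then $\lambda_1(\mathsf{R}_\theta B)=0$ for a set of
$\theta\in[0,2\pi]$ of measure at least $\pi$.
\end{theorem}

By Fubini's theorem, for any measure $\nu$ supported near the identity there is
then a $\theta$ such that $\mathsf{R}_\theta B$ has one-point spectrum with
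probability at least $1/2$.
So, for this system and $G=\SL(2,\R)$, simple spectrum is prevalent in $C^\alpha$
when $\alpha<1/2$ and is not when $\alpha>1/2$.

\begin{rem}
Theorem~\ref{t.sharp} concerns prevalence only. For $\SL(2,\R)$, density persists
above the threshold by~\cite{Avi}. We make no claim about density above the
threshold for the other groups.
\end{rem}

Our main tool is an estimate for the sums
$$
\Lambda_k(A) = \lambda_1(A)+\cdots+\lambda_k(A)
= \inf_n \frac1n \int \log\|\wedgek A^n\| \, d\mu .
$$
Given a set $Y$ of positive measure, let $r_Y$ be the first return time to $Y$,
and let $A_Y(y) = A^{r_Y(y)}(y)$ be the \emph{induced cocycle}.
Since $\Lambda_k$ is an infimum, finite products bound it from above; this is
the source of the semicontinuity in~\cite{ArBoc}.
After a perturbation supported on $Y$, they also bound it from below.

\begin{theorem} \label{t.formula}
There are a polynomial map $\Theta:\R^p\to G'$ with $\Theta(0)=I$ and a constant $C$,
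depending only on $G$, such that the following holds.
Let $A\in\GIC$, and let $\chi:X\to[0,1]$ be a measurable function such that
$Y=\{\chi>0\}$ has positive measure.
Put $A_\zeta(x) = A(x)\,\Theta(\chi(x)\zeta)$.
If $\zeta$ is uniformly distributed in $[-1,1]^p$ then, for $k=1,\ldots,d$,
$$
\E \left| \Lambda_k(A_\zeta) - \int_Y \log\|\wedgek A_Y\| \, d\mu \right|
\le C \int_Y \log\frac{e}{\chi} \, d\mu .
$$
\end{theorem}

The right hand side does not involve $A$ or $T$, and it depends only logarithmically
on the size of the perturbation.

\section{Proofs} \label{s.3}

The letters $C$ and $c$ denote positive constants that depend only on $G$,
and also on $X$ and $\alpha$ when H\"older norms are involved.
They never depend on the cocycle.

\smallskip

We begin with some linear algebra.
Realize $\Sp(d,\K)$ as the group of the bilinear form
$\omega(e_i,e_j)=(-1)^i\delta_{i+j,d+1}$, and let $K$ be the group of unitary matrices in $G'$.
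For each of our groups, the following facts are standard.
\begin{itemize}
\item
Every $g\in G$ is a product $uau'$, where $u,u'\in K$ and $a$ is diagonal
with entries of non-increasing modulus. The group $K$ contains an antidiagonal matrix.
\item
In the Gram--Schmidt decomposition $g=u(g)\,b(g)$, with $u(g)$ unitary and $b(g)$ upper
triangular with positive diagonal, one has $u(g)\in G$.
\item
The Lie algebra of $G'$ contains the matrix $H=\mathrm{diag}(d-1,d-3,\ldots,1-d)$
and the shift $N$, defined by $Ne_1=0$ and $Ne_j=e_{j-1}$.
\end{itemize}

The nilpotent matrices in the Lie algebra of $G'$ span an ideal, hence the whole algebra.
Fix a real basis $N_1,\ldots,N_q$ made of such matrices, and put
$$
\Gamma(z) = e^{z_1N_1}\cdots e^{z_qN_q}, \qquad z\in\R^q .
$$
This is a polynomial map, and a local diffeomorphism at $0$ into the connected group $G'$.
The map in theorem~\ref{t.formula} will be
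$$
\Theta(z',s,z'') = \Gamma(z')\,e^{sN}\,\Gamma(z''), \qquad (z',s,z'')\in\R^{2q+1}.
$$
From now on, the real parameters $s$, $s_i$ and the coordinates of
$z$, $z'$, $z''$, $\zeta$ are independent and uniformly distributed in $[-1,1]$.

Given $k$, write $e^+=e_1\wedge\cdots\wedge e_k$ and $e^-=e_{d-k+1}\wedge\cdots\wedge e_d$.
The minor of $e^{sN}$ with rows $i_1,\ldots,i_k$ and columns $j_1,\ldots,j_k$
is a multiple of $s^{\sum j_l-\sum i_l}$.
The largest degree, $k(d-k)$, occurs only in the upper right corner.
That minor is the Wronskian of $k$ distinct monomials, so it is not zero.
Hence, for some $c_k\neq0$,
\begin{equation} \label{e.rankone}
(\wedgek e^{sN})\,v = c_k\, s^{k(d-k)} \langle v,e^-\rangle\, e^+
+ \text{terms of lower degree in $s$.}
\end{equation}

\begin{lemma} \label{l.poly}
Let $P(s_1,\ldots,s_l)$ be a complex polynomial of degree at most $D_i$ in $s_i$,
and let $a$ be any of its coefficients. Then
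$$
\E\log|P| \ge \log|a| - C(D_1+\cdots+D_l).
$$
\end{lemma}

\begin{proof}
For $l=1$, write $P(s)=b\prod_j(s-r_j)$.
Then $|a|\le 2^{D_1}|b|\prod_j\max(1,|r_j|)$, while
$\E\log|s-r|\ge\log^+|r|-C$ for every $r\in\C$.
The general case follows by integrating one variable at a time.
\end{proof}

\begin{lemma} \label{l.coef}
For every $g\in G$ and $a,b\in(0,1]$,
$$
\E \log \big| \big\langle \wedgek\big(\Gamma(az'')\,g\,\Gamma(bz')\big)e^+,\, e^- \big\rangle \big|
\ge \log\|\wedgek g\| - C\log\frac ea - C\log\frac eb \,.
$$
\end{lemma}

\begin{proof}
The functions $F_g(g'',g')=\langle\wedgek(g''gg')e^+,e^-\rangle$ lie in a fixed
finite dimensional space of real analytic functions on $G'\times G'$.
This manifold is connected and the image of $\Gamma\times\Gamma$ has interior.
So the largest modulus of a coefficient of the polynomial $F\circ(\Gamma\times\Gamma)$
defines a norm on that space. It is therefore at least $c\,\sup_{K\times K}|F|$.

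By the decomposition $g=uau'$, we have $\sup_{K\times K}|F_g|=\|\wedgek g\|$.
It follows that the polynomial in the statement, whose degree is bounded, has a
coefficient of modulus at least $c\,(ab)^C\|\wedgek g\|$.
Now apply lemma~\ref{l.poly}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t.formula}]
We may assume that $\log\chi$ is integrable on $Y$.
Let $T_Y$ be the first return map, which preserves $\mu|_Y$.
Given $y\in Y$, write $y_j=T_Y^j y$ and $\chi_j=\chi(y_j)$.
The perturbation is trivial outside $Y$, so the product of $A_\zeta$ along $m$ returns is
$$
P_m(y) = A_Y(y_{m-1})\,\Theta(\chi_{m-1}\zeta) \cdots A_Y(y_0)\,\Theta(\chi_0\zeta).
$$
By Kac's formula, $\log\|A_Y^{\pm1}\|$ is integrable on $Y$ and
\begin{equation} \label{e.kac}
\Lambda_k(A_\zeta) = \lim_{m\to\infty} \frac1m \int_Y \log\|\wedgek P_m\| \, d\mu .
\end{equation}
Let $J=\int_Y\log\|\wedgek A_Y\|\,d\mu$.
Every term of the sequence in~\eqref{e.kac} is at most $J+C\mu(Y)$, and so
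\begin{equation} \label{e.upper}
\Lambda_k(A_\zeta) \le J + C\mu(Y) \quad\text{for all $\zeta$.}
\end{equation}

\smallskip

For the lower bound, write $\zeta=(z',s,z'')$ and
$$
M_j = \Gamma(\chi_{j+1}z'')\,A_Y(y_j)\,\Gamma(\chi_j z').
$$
Then
$$
\Gamma(\chi_m z'')\,P_m(y)\,\Gamma(\chi_0z'')^{-1}
= M_{m-1}e^{s\chi_{m-1}N} \cdots M_0\, e^{s\chi_0N}.
$$
Call this matrix $Q$, and consider $\langle(\wedgek Q)e^-,e^-\rangle$ as a polynomial in $s$.
Its modulus is at most $C\|\wedgek P_m(y)\|$ for $|s|\le1$.
By~\eqref{e.rankone} its degree is at most $mk(d-k)$, and the coefficient of that degree is
$$
\prod_{j=0}^{m-1} c_k\, \chi_j^{k(d-k)} \big\langle (\wedgek M_j)e^+,e^- \big\rangle .
$$
Average over $s$ with lemma~\ref{l.poly}.
Then average the logarithm of each factor over $z'$ and $z''$ with lemma~\ref{l.coef}.
We obtain
$$
\E\log\|\wedgek P_m(y)\| \ge
\sum_{j=0}^{m-1}\log\|\wedgek A_Y(y_j)\| - C\sum_{j=0}^{m}\log\frac{e}{\chi_j} \,.
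$$
Integrate over $Y$, divide by $m$ and let $m\to\infty$.
The terms in~\eqref{e.kac} are uniformly bounded above, so Fatou's lemma gives
$$
\E\,\Lambda_k(A_\zeta) \ge J - C\int_Y\log\frac e\chi\,d\mu .
$$
Together with~\eqref{e.upper}, this proves the theorem.
\end{proof}

\smallskip

Next we show that independent noise separates singular values,
whatever matrices are placed between the random ones.
Let $\kappa_1(g)\ge\ldots\ge\kappa_d(g)$ be the logarithms of the singular values of $g$, and put
$$
\gamma_k(g) = \kappa_k(g)-\kappa_{k+1}(g) \ge 0, \qquad k=1,\ldots,d-1.
$$

\begin{lemma} \label{l.noise}
There is $\eps_0\in(0,1/3)$ with the following property.
Let $0<\eps<\eps_0$ and $A_0,\ldots,A_m\in G$, where $m\ge1$.
Let $L_1,\ldots,L_m$ be independent copies of $\Gamma(\eps z)$, and
$P=A_mL_m\cdots A_1L_1A_0$.
Then, for all $t\ge1$,
$$
\P\{\gamma_k(P)\le t\} \le \frac Ct + \frac{Ct}{\eps\sqrt m} \,.
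$$
\end{lemma}

\begin{proof}
Let $\sigma(g)\in\R^d$ be the vector of logarithms of the diagonal entries of $b(g)$.
Then
\begin{equation} \label{e.iwasawa}
u(g'g)=u(g'u(g)), \qquad \sigma(g'g)=\sigma(g'u(g))+\sigma(g),
\end{equation}
and $\sigma_1(g)+\cdots+\sigma_k(g)=\log\|(\wedgek g)e^+\|$.
For any $g\in G$, the quantity
$$
\log\|\wedgek(g\,\Gamma(z'))e^+\| - \log\|\wedgek g\|
$$
is at most $C$. Its expectation is at least $-C$, by lemma~\ref{l.coef} with $a=b=1$.
Hence $\E\,|\sigma_j(g\,\Gamma(z'))-\kappa_j(g)|\le C$ for every $j$.
Take $z'$ independent of the $L_l$.
By Markov's inequality, it is enough to show that for each fixed $z'$ the variable
$$
S = (\sigma_k-\sigma_{k+1})\big(P\,\Gamma(z')\big)
$$
satisfies $\P\{|S|\le2t\}\le Ct/(\eps\sqrt m)$.

\smallskip

For small $\eps$, the law of $\Gamma(\eps z)$ has density at least $c\,\eps^{-q}$,
with respect to Haar measure on $G'$, on a ball of radius $c\,\eps$ around the identity.
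Choose $c_1>0$ small. Let $D=e^{c_1\eps H}$, let $L'$ be Haar distributed in the
ball of radius $c_1\eps$ around the identity, and let $\xi\in\{0,1\}$ be an independent fair coin.
For every unitary $u\in G$, the law of $L'uD^\xi u^{-1}$ is supported in the first ball
and has density at most $C\eps^{-q}$.
So there is a constant $c_0\in(0,1)$ such that
$$
\text{law of }\Gamma(\eps z) = c_0\cdot(\text{law of }L'uD^\xi u^{-1}) + (1-c_0)\,\pi_u ,
$$
where $\pi_u$ is a probability measure.

We use this to generate the matrices $L_l$ one after the other.
Put $P_0=A_0\Gamma(z')$, $P_l=A_lL_lP_{l-1}$ and $u_l=u(P_l)$.
With probability $c_0$, independently of the past, declare the step $l$ \emph{free} and set
$$
L_l = L_l'\,u_{l-1}D^{\xi_l}u_{l-1}^{-1},
$$
where $(L_l',\xi_l)$ is a new copy of $(L',\xi)$.
Otherwise draw $L_l$ from $\pi_{u_{l-1}}$.
The conditional law of $L_l$ given the past is always that of $\Gamma(\eps z)$,
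so the $L_l$ have the required joint law.

At a free step, $A_lL_lu_{l-1}=A_lL_l'u_{l-1}D^{\xi_l}$.
Multiplying a matrix on the right by $D$ does not change its unitary part, and
it adds $c_1\eps H$ to $\sigma$.
By~\eqref{e.iwasawa} and induction, the matrices $u_l$ do not depend on the coins, and
$$
S = S_0 + 2c_1\eps\sum_{l\text{ free}}\xi_l ,
$$
where $S_0$ and the set of free steps are independent of the coins.
If there are $M$ free steps, the conditional probability that $|S|\le2t$ is therefore
at most $Ct/(\eps\sqrt{M+1})$.
Finally $M$ is binomial with parameters $m$ and $c_0$, and so
$\E\,(M+1)^{-1/2}\le(c_0m)^{-1/2}$.
\end{proof}

\smallskip

The next lemma chooses the set on which we are going to induce.

\begin{lemma} \label{l.marks}
Let $W_1,\ldots,W_r$ be disjoint Borel sets of diameter at most $\delta$, called cells.
Let $\varphi:X\to[0,1]$ be a measurable function, positive exactly on their union $W$, such that
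$$
\mu\{\varphi=1\}\ge\frac13 \qquad\text{and}\qquad
\int_W\log\frac e\varphi\,d\mu\le C .
$$
Assume $n\ge24$ and $\mu\{\tau_\delta\le n\}\le1/24$, and put $m=\lfloor n/24\rfloor$.
Then there are a union of cells $Y$ and a set $Y'\subset Y$ such that:
\begin{itemize}
\item[(a)]
$\mu(Y') > c\int_Y\log(e/\varphi)\,d\mu$;
\item[(b)]
for each $y\in Y'$, there are $m$ cells that the excursion
$y,Ty,\ldots,T^{r_Y(y)-1}y$ visits exactly once, and at a point where $\varphi=1$.
\end{itemize}
\end{lemma}

\begin{proof}
The points of $W$ that return to their own cell within $n$ forward iterates
have measure at most $1/24$.
The same holds for backward iterates, because first return maps preserve the measure.
Let $V$ be the set of points where $\varphi=1$ and neither kind of return occurs.
Then $\mu(V)\ge1/4$.
Let $E$ be the set of $x$ such that the segment $x,Tx,\ldots,T^{n-1}x$ has at least $n/8$ points
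in $V$. Then $\mu(V)\le\mu(E)+1/8$, so $\mu(E)\ge1/8$.

Mark each cell independently with probability $1/n$.
Let $Y$ be the union of the marked cells, and let $Y'$ be the set of all $y\in Y$ with the
property in~(b).

Fix $x\in E$.
Its segment meets at most $n$ cells and has at least $3m$ points in $V$.
Each of these points lies in a cell that the segment visits only once.
Consider the event that exactly two of the cells met by the segment are marked,
one containing one of its first $m$ points in $V$, and the other containing one of its
last $m$ points in $V$.
This event has probability at least $(m/n)^2(1-1/n)^n\ge c$.
When it occurs, the point of the segment in the first marked cell belongs to $Y'$.
Integrating over $x\in E$, we get $n\,\E\,\mu(Y')\ge c$.

On the other hand, $n\,\E\int_Y\log(e/\varphi)\,d\mu\le C$.
Hence some marking satisfies~(a).
\end{proof}

We now combine these results at one scale.
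Here $\alpha\ge0$, and $\alpha\le1$ unless $X$ is a manifold.

\begin{lemma} \label{l.layer}
Let $0<w\le\delta/2<1$.
Suppose there are finitely many Borel sets $V_i$ of diameter at most $\delta/2$,
at mutual distances at least $w$, and of total measure at least $1/3$.
Assume $n\ge24$, $\mu\{\tau_\delta\le n\}\le1/24$, and $0<\eps<\eps_0$.
Then there is a random map $B\in C^\alpha(X,G')$, with compactly supported law,
such that $\|B-I\|_\alpha\le C\eps w^{-\alpha}$ and, for every $A\in\GIC$,
$$
\P\{\text{the spectrum of $AB$ is not simple}\}
\le \frac{C\log(1/\eps)}{(\eps^2n)^{1/4}} \,.
$$
\end{lemma}

\begin{proof}
Take $f:X\to[0,1]$ equal to $1$ on $\bigcup V_i$ and to $0$ at distance at least $w/3$ from it,
with Lipschitz constant at most $C/w$.
On a manifold, take $f$ smooth, with derivatives of order $l$ bounded by $C_l w^{-l}$.
Fix a smooth function $\psi:\R\to[0,1]$ that vanishes exactly on $(-\infty,0]$,
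equals $1$ on $[1,\infty)$, and has integrable logarithm on $(0,1)$.
For instance, let $\psi(v)=\exp(-v^{-1/2})$ for small $v>0$.

By Fubini's theorem there is $v\in[0,1]$ such that $\varphi=\psi(2f-v)$ satisfies
$$
\int_{\{\varphi>0\}}\log\frac e\varphi\,d\mu\le C .
$$
Let $W_i$ be the part of $\{\varphi>0\}$ within distance $w/3$ of $V_i$.
These sets are disjoint and have diameter at most $\delta$.
Lemma~\ref{l.marks} gives $m$, $Y$ and $Y'$.

Let $\chi=\eps\varphi$ on $Y$ and $\chi=0$ elsewhere.
Take an independent copy $z^{(i)}$ of $z$ for each cell, and define
$$
B(x) = \Gamma\big(\eps\varphi(x)z^{(i)}\big)\;\Theta\big(\chi(x)\zeta\big)
\quad\text{for $x\in W_i$,}
$$
and $B(x)=I$ outside the cells.
Near each $V_i$, the map $B-I$ is a smooth function of $f$ that vanishes where $f=0$ and has
derivatives of size $O(\eps)$. Therefore $\|B-I\|_\alpha\le C\eps w^{-\alpha}$.
Moreover $B$ depends continuously on finitely many parameters in $[-1,1]$.

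\smallskip

Fix $A\in\GIC$ and $k<d$.
Put $t=(\eps^2n)^{1/4}$; we may assume $t\ge1$.
Let $\widetilde A$ be the product of $A$ and the first factor of $B$, so that
$AB=\widetilde A_\zeta$ in the notation of theorem~\ref{t.formula}. Let
$$
J = \int_Y\gamma_k(\widetilde A_Y)\,d\mu .
$$

Fix $y\in Y'$, and condition on all the $z^{(i)}$ except those of the $m$ cells given by
lemma~\ref{l.marks}(b).
Then $\widetilde A_Y(y)$ is a product of the form considered in lemma~\ref{l.noise}.
So $\gamma_k(\widetilde A_Y(y))\le t$ with probability at most $C/t$.
By Markov's inequality, except with probability $C/t$, the points $y\in Y'$ where this happens
have measure at most $\mu(Y')/2$. Since $\gamma_k\ge0$, we conclude that
\begin{equation} \label{e.J}
\P\{J< t\,\mu(Y')/2\}\le C/t .
\end{equation}

Now observe that $\lambda_k-\lambda_{k+1}=2\Lambda_k-\Lambda_{k-1}-\Lambda_{k+1}$, where
$\Lambda_0=0$, and that $\gamma_k$ is the same combination of the logarithms of the norms of
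the exterior powers.
Apply theorem~\ref{t.formula} to $\widetilde A$, for fixed values of the $z^{(i)}$.
With lemma~\ref{l.marks}(a), it gives
$$
\E\,\big|\lambda_k(AB)-\lambda_{k+1}(AB)-J\big|
\le C\int_Y\log\frac{e}{\eps\varphi}\,d\mu
\le C\log(1/\eps)\,\mu(Y').
$$
Since $\mu(Y')>0$, Markov's inequality and~\eqref{e.J} show that
$\lambda_k(AB)=\lambda_{k+1}(AB)$ with probability at most $C\log(1/\eps)/t$.
Summing over $k$ completes the proof.
\end{proof}

\smallskip

\begin{proof}[Proof of theorems~\ref{t.cont} and~\ref{t.holder}]
Put $\alpha=0$ in the case of theorem~\ref{t.cont}.
We claim that for every $\eta>0$ there is a random $B\in C^\alpha(X,G')$, with compactly
supported law, such that $\|B-I\|_\alpha<\eta$ and
\begin{equation} \label{e.claim}
\P\{\text{the spectrum of $AB$ is not simple}\}<\eta
\quad\text{for every $A\in\GIC$.}
\end{equation}

\smallskip

Consider first $\alpha=0$.
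Choose $\eps$ small, and then $n$ so large that the bound in lemma~\ref{l.layer} is less than $\eta$.
Almost no point is periodic, so $\mu\{\tau_\delta\le n\}\le1/24$ for small $\delta$.
Partition $X$ into finitely many Borel sets of diameter at most $\delta/2$,
and let the $V_i$ be compact subsets of them with total measure at least $1/3$.
Their mutual distances are bounded below by some $w>0$, and lemma~\ref{l.layer} gives the claim.

\smallskip

For $\alpha>0$ we need a lower bound on $w$.
We obtain it by the ball growing argument of Leighton and Rao~\cite{LeiRao}.
There is $D$ such that, for all small $\delta$, the space $X$ is covered by at most
$\delta^{-D}$ balls of radius $\delta/16$.
Let $l_0=\lceil\log_2(3\delta^{-D})\rceil+1$ and $w=\delta/(8l_0)$.

Start with $Z=X$.
As long as $\mu(Z)\ge1/3$, pick a ball of the cover that meets $Z$ in measure at least $\delta^D/3$.
Let $U_l$ be the concentric ball of radius $\delta/16+lw$.
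The measure of $Z\cap U_l$ cannot double $l_0$ times, so there is $l<l_0$ with
$$
\mu(Z\cap U_{l+1})\le2\mu(Z\cap U_l).
$$
Take $Z\cap U_l$ as the next set $V_i$, and replace $Z$ by $Z\smallsetminus U_{l+1}$.
This process stops after finitely many steps.
The sets $V_i$ have diameter at most $\delta/2$ and mutual distances at least $w$.
Their total measure is at least half of the measure removed, hence at least $1/3$.

Now choose $\beta$ and $\rho$ with $2\alpha<2\beta<\rho<R$, and put
$\eps=\delta^\beta$ and $n=\lfloor\delta^{-\rho}\rfloor$.
By the definition of $R$, we have $\mu\{\tau_\delta\le n\}\le1/24$ along a sequence $\delta\to0$.
Since $w\ge c\,\delta/\log(1/\delta)$, both $\eps w^{-\alpha}$ and
$(\eps^2n)^{-1/4}\log(1/\eps)$ tend to $0$.
So the claim follows again from lemma~\ref{l.layer}.

\smallskip

To finish, let $B_1,B_2,\ldots$ be independent random maps given by the claim,
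with $2^{-j}\eta$ in place of $\eta$.
If $\eta$ is small, the product $B=B_1B_2\cdots$ converges in $C^\alpha$, uniformly on
the product of the supports. So its law $\nu$ has compact support, and
$\|B-I\|_\alpha\le C\eta$.

Fix $A\in\GIC$.
The functions $B\mapsto\Lambda_k(AB)$ are infima of continuous functions,
so simplicity of the spectrum of $AB$ is a Borel condition.
Given $j$, write $B=B_{<j}B_jB_{>j}$.
Conjugating by $B_{>j}$, we see that $AB$ has the same exponents as $A'B_j$, where
$$
A'(x) = B_{>j}(Tx)\,A(x)\,B_{<j}(x).
$$
The cocycle $A'$ belongs to $\GIC$ and is independent of $B_j$.
By~\eqref{e.claim}, the spectrum of $AB$ fails to be simple with probability at most $2^{-j}\eta$.
As $j$ is arbitrary, this probability is zero.
\end{proof}

\smallskip

\begin{proof}[Proof of corollary~\ref{c.examples}]
In each case we bound $R$ from below.

\smallskip

(a) Let $h'<h$ and $0<\theta<1$.
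Given $x_0\in X$, for Lebesgue almost every radius $r$ the set
$\{x ;\; |\dist(x,x_0)-r|\le t\}$ has measure $O(t)$ as $t\to0$.
Using finitely many small balls with such radii, we obtain a finite partition $\mathcal P$
with $h_\mu(T,\mathcal P)>h'$ and the following property: the points within distance $t$ of an atom other than
their own have measure $O(t)$.

Let $m=\lfloor\theta\log(1/\delta)/\log L\rfloor$, so that $L^m\delta\le\delta^{1-\theta}$.
For $x$ outside a set of measure $O(m\,\delta^{1-\theta})$, every point within distance $\delta$
of $x$ lies in the same atom of $\bigvee_{|l|\le m}T^{-l}\mathcal P$ as $x$.
By the theorem of Ornstein and Weiss~\cite{OrnWei}, the first return time of $x$ to this atom
is $\exp\big(2m\,h_\mu(T,\mathcal P)+o(m)\big)$, in measure.
Hence $\mu\{\tau_\delta\le e^{2mh'}\}\to0$, and so $R\ge2\theta h'/\log L$.
It follows that $R\ge2h/\log L$.

\smallskip

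(b) Let $q_j$ be the continued fraction denominators of the first coordinate $v_1$ of the
translation vector $v$.
For $0<n<q_j$ we have $\dist(nv_1,\Z)>1/(2q_j)$.
Thus $\tau_\delta\ge q_j$ for $\delta=1/(2q_j)$, and $R\ge1$.

\smallskip

(c) By the Borel--Cantelli lemma, almost every $v$ satisfies, for each $\theta>0$, the inequality
$\dist(nv,\Z^m)\ge n^{-1/m-\theta}$ for all large $n$. Hence $R\ge m$.
\end{proof}

\smallskip

\begin{proof}[Proof of theorem~\ref{t.sharp}]
Let $n_0=1$ and $n_j=2^{j!}$ for $j\ge1$.
Let $X$ be the inverse limit of the groups $\Z/n_j\Z$, with Haar measure $\mu$, and let $Tx=x+1$.
For $x\ne y$ put $\dist(x,y)=1/n_j$, where $j$ is the least index such that
$x\not\equiv y \pmod{n_j}$.
If $1/n_{j+1}\le\delta<1/n_j$, the closed balls of radius $\delta$ are the $n_j$ classes
modulo $n_j$, and $\tau_\delta=n_j$ everywhere.
Hence $X$ has upper box dimension $1$, and $R=1$.

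Let $\alpha>1/2$. Write $B=e^\phi$, where $\phi:X\to\mathfrak{sl}(2,\R)$ and
$\|\phi\|_\alpha\le\eta$, with $\eta$ small.
Let $\phi_j$ be the average of $\phi$ on the classes modulo $n_j$. Then
$$
\|\phi_{j+1}-\phi_j\|_0 \le \eps_j, \qquad\text{where}\quad \eps_j=\eta\,n_{j+1}^{-\alpha}.
$$
For $\theta\in\C$, put $\ell_j(\theta)=\lambda_1(\mathsf{R}_\theta e^{\phi_j})$.
The cocycle $\mathsf{R}_\theta e^{\phi_j}$ is periodic, so $n_j\ell_j(\theta)$ is the
logarithm of the spectral radius of its product over one period.
In particular $\ell_j$ is continuous, and it is harmonic outside its zero set $\Sigma_j$.
We are going to show that the sets $\Sigma_j$ have a large intersection.

\smallskip

In the basis of eigenvectors of the rotations, $\SL(2,\R)$ preserves the unit disk of the projective line,
and $\mathsf{R}_\theta$ acts on it as multiplication by $e^{2i\theta}$.
If $\im\theta>0$, the product over one period therefore has a fixed point in the disk.
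By the Schwarz lemma, its multiplier has modulus at most $e^{-2n_j\im\theta}$.
Since $\ell_j(\bar\theta)=\ell_j(\theta)$, we get
$$
\ell_j(\theta)\ge|\im\theta| \quad\text{for all $\theta\in\C$.}
$$
Thus $\Sigma_j$ is real, and we regard it as a subset of $\R/2\pi\Z$.
It is the set where a trigonometric polynomial of degree $n_j$, the trace, lies in $[-2,2]$.
So it has at most $4n_j$ boundary points.
Moreover, the mean value property on the largest disk centered at $\theta$ that avoids $\Sigma_j$
gives
\begin{equation} \label{e.gap}
\ell_j(\theta)\ge\frac2\pi\dist(\theta,\Sigma_j) \quad\text{for real $\theta$.}
\end{equation}

\smallskip

Next we claim that, if $t=\im\theta\in(0,1]$, then
\begin{equation} \label{e.second}
|\ell_{j+1}(\theta)-\ell_j(\theta)|\le C\min(1,\eps_j/t)^2 .
\end{equation}
Both exponents are bounded, so we may assume that $\eps_j/t$ is small.
For complex $v$ with $|v|<c\,t/\eps_j$, the matrices
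$$
F_v(x) = \mathsf{R}_\theta\exp\big(\phi_j(x)+v(\phi_{j+1}(x)-\phi_j(x))\big)
$$
are bounded and map the closed unit disk into its interior.
So their product over $n_{j+1}$ iterates has a simple eigenvalue $\xi(v)$ of largest modulus,
which is holomorphic in $v$.
Hence $\lambda_1(F_v)=n_{j+1}^{-1}\log|\xi(v)|$ is a bounded harmonic function on
the disk $|v|<c\,t/\eps_j$.

Let $\Pi(x)$ be the spectral projection, for the eigenvalue $\xi(0)$, of the product of $F_0$ over a period
starting at $x$. Then
$$
\frac{\xi'(0)}{\xi(0)} = \sum_{x \bmod n_{j+1}}
\tr\big(\Pi(x)\,F_0(x)^{-1}\,\partial_vF_v(x)|_{v=0}\big).
$$
Each term is the value at $\phi_{j+1}(x)-\phi_j(x)$ of a linear functional that depends only on
$x$ modulo $n_j$.
Since $\phi_{j+1}-\phi_j$ has zero average on each class modulo $n_j$, the sum vanishes.
So our harmonic function has zero gradient at $v=0$.
Comparing its values at $0$ and $1$ gives~\eqref{e.second}.

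\smallskip

Let $0<r\le1$, and let $\Sigma_j'$ be the set of $a$ such that $[a-r,a+r]\subset\Sigma_j$.
For such an $a$, the function $u=\ell_{j+1}-\ell_j$ is harmonic in the upper half disk with center
$a$ and radius $r$, and is continuous on its closure.
On the diameter it equals $\ell_{j+1}\ge0$.

Consider the harmonic measure of this half disk seen from $a+ir/2$.
Its density with respect to arc length is at least $c/r$ on the middle half of the diameter,
and at most $C\,r^{-2}\im\theta$ on the semicircle.
By the Poisson formula and~\eqref{e.second},
$$
\frac cr\int_{a-r/2}^{a+r/2}\ell_{j+1}\,d\theta
\le |u(a+ir/2)| + \frac{C}{r^2}\int_{\text{semicircle}}|u|\,\im\theta\;|d\theta|
\le \frac{C\eps_j^2\log(1/\eps_j)}{r^2} \,.
$$
Covering $\Sigma_j'$ by at most $C/r$ such intervals, we get
\begin{equation} \label{e.sumrule}
\int_{\Sigma_j'}\ell_{j+1}\,d\theta \le \frac{C\eps_j^2\log(1/\eps_j)}{r^2} \,.
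\end{equation}

Now put $\beta_j=2^{-j}/100$, $r=\beta_j/n_j$ and $r'=\beta_j/n_{j+1}$.
The points within distance $r$ of $\partial\Sigma_j$, or within distance $r'$ of
$\partial\Sigma_{j+1}$, have measure at most $16\beta_j$.
Any other point of $\Sigma_j\smallsetminus\Sigma_{j+1}$ lies in $\Sigma_j'$, and satisfies
$\ell_{j+1}\ge2r'/\pi$ by~\eqref{e.gap}.
So~\eqref{e.sumrule} gives
$$
|\Sigma_j\smallsetminus\Sigma_{j+1}|
\le 16\beta_j + C\beta_j^{-3}\,n_j^2\,n_{j+1}^{1-2\alpha}\,\eta^2\log(n_{j+1}/\eta).
$$
Since $\alpha>1/2$ and $n_j\le n_{j+1}^{1/(j+1)}$, the last terms form a convergent series,
whose sum tends to $0$ with $\eta$.
Also $|\Sigma_0|\to2\pi$ as $\eta\to0$, because $\phi_0$ is a constant of norm at most $\eta$.
Hence $\Sigma=\bigcap_j\Sigma_j$ has measure at least $\pi$ if $\eta$ is small.

\smallskip

It remains to pass to the limit.
Let $\ell(\theta)=\lambda_1(\mathsf{R}_\theta B)$ for real $\theta$.
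By upper semicontinuity, $\limsup\ell_j\le\ell$ at every point.
The functions $\ell_j$ are uniformly bounded, so $\int(\ell_j-\ell)^+\,d\theta\to0$.
The Herman--Avila--Bochi formula~\cite{AvBoc} states that
$$
\frac1{2\pi}\int_0^{2\pi}\lambda_1(\mathsf{R}_\theta F)\,d\theta
= \int\log\frac{\|F\|+\|F\|^{-1}}{2}\,d\mu
$$
for every bounded $F:X\to\SL(2,\R)$.
It implies that $\int\ell_j\,d\theta\to\int\ell\,d\theta$.
Therefore $\ell_j\to\ell$ in $L^1$, and $\ell$ vanishes almost everywhere on $\Sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ArBoc}
A.~Arbieto and J.~Bochi.
$L^p$-generic cocycles have one-point Lyapunov spectrum.
\emph{Stoch. Dyn.} 3 (2003), 73--81.

\bibitem{ArCon}
L.~Arnold and N.~D.~Cong.
On the simplicity of the Lyapunov spectrum of products of random matrices.
\emph{Ergodic Theory Dynam. Systems} 17 (1997), 1005--1025.

\bibitem{ArCon2}
L.~Arnold and N.~D.~Cong.
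Linear cocycles with simple Lyapunov spectrum are dense in $L^\infty$.
\emph{Ergodic Theory Dynam. Systems} 19 (1999), 1389--1404.

\bibitem{AFGQ}
J.~Atnip, G.~Froyland, C.~Gonz\'alez-Tokman and A.~Quas.
Universal gap growth for Lyapunov exponents of perturbed matrix products.
Preprint, 2023.

\bibitem{Avi}
A.~Avila.
Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles.
\emph{J. Amer. Math. Soc.} 24 (2011), 999--1014.

\bibitem{AvBoc}
A.~Avila and J.~Bochi.
A formula with some applications to the theory of Lyapunov exponents.
\emph{Israel J. Math.} 131 (2002), 125--137.

\bibitem{AvDam}
A.~Avila and D.~Damanik.
Generic singular spectrum for ergodic Schr\"odinger operators.
\emph{Duke Math. J.} 130 (2005), 393--400.

\bibitem{AvVi}
A.~Avila and M.~Viana.
Simplicity of Lyapunov spectra: a sufficient criterion.
\emph{Port. Math.} 64 (2007), 311--376.

\bibitem{BBCMVX}
M.~Bessa, J.~Bochi, M.~Cambrainha, C.~Matheus, P.~Varandas and D.~Xu.
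Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases.
\emph{Bull. Braz. Math. Soc.} 49 (2018), 73--87.

\bibitem{Boc}
J.~Bochi.
Genericity of zero Lyapunov exponents.
\emph{Ergodic Theory Dynam. Systems} 22 (2002), 1667--1696.

\bibitem{BocVi}
J.~Bochi and M.~Viana.
The Lyapunov exponents of generic volume-preserving and symplectic maps.
\emph{Ann. of Math.} 161 (2005), 1423--1485.

\bibitem{BonVi}
C.~Bonatti and M.~Viana.
Lyapunov exponents with multiplicity 1 for deterministic products of matrices.
\emph{Ergodic Theory Dynam. Systems} 24 (2004), 1295--1330.

\bibitem{Chu}
V.~Chulaevsky.
Anderson localization for generic deterministic operators.
\emph{J. Funct. Anal.} 262 (2012), 1230--1250.

\bibitem{DeiKil}
P.~Deift and R.~Killip.
On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with
square summable potentials.
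\emph{Comm. Math. Phys.} 203 (1999), 341--347.

\bibitem{FurKes}
H.~Furstenberg and H.~Kesten.
Products of random matrices.
\emph{Ann. Math. Statist.} 31 (1960), 457--469.

\bibitem{GolMar}
I.~Ya.~Gol'dsheid and G.~A.~Margulis.
Lyapunov indices of a product of random matrices.
\emph{Russian Math. Surveys} 44 (1989), no.~5, 11--71.

\bibitem{GuiRau}
Y.~Guivarc'h and A.~Raugi.
Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence.
\emph{Z. Wahrsch. Verw. Gebiete} 69 (1985), 187--242.

\bibitem{Her}
M.~R.~Herman.
Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le
caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2.
\emph{Comment. Math. Helv.} 58 (1983), 453--502.

\bibitem{HSY}
B.~R.~Hunt, T.~Sauer and J.~A.~Yorke.
Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces.
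\emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{Kni}
O.~Knill.
Positive Lyapunov exponents for a dense set of bounded measurable $\SL(2,\R)$-cocycles.
\emph{Ergodic Theory Dynam. Systems} 12 (1992), 319--331.

\bibitem{LeiRao}
T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms.
\emph{J. ACM} 46 (1999), 787--832.

\bibitem{OrnWei}
D.~S.~Ornstein and B.~Weiss.
Entropy and data compression schemes.
\emph{IEEE Trans. Inform. Theory} 39 (1993), 78--83.

\bibitem{Sau}
B.~Saussol.
Recurrence rate in rapidly mixing dynamical systems.
\emph{Discrete Contin. Dyn. Syst.} 15 (2006), 259--267.

\bibitem{Via}
M.~Viana.
Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents.
\emph{Ann. of Math.} 167 (2008), 643--680.

\bibitem{Xu}
D.~Xu.
Density of positive Lyapunov exponents for symplectic cocycles.
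\emph{J. Eur. Math. Soc.} 21 (2019), 3143--3190.

\end{thebibliography}

\end{document}
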